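# Stable finite-time pinch-off for the Muskat and Hele-Shaw problems with surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a neck of viscous fluid can pinch off in finite time in the two-dimensional Muskat (Hele-Shaw) problem with surface tension. This happens for an open set of smooth initial interfaces, with no symmetry imposed. The result covers closed and periodic interfaces, one or two phases, and arbitrary viscosities and densities. The neck width is asymptotic to an explicit multiple of $(T-t)/\log^2(T-t)$. The curvature stays bounded while the velocity blows up. The same proof gives stable finite-time rupture for the lubrication model $h_t+(hh_{xxx})_x=0$.

## 1. Introduction

Let $\mathcal M$ be the plane or the cylinder $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$. A smooth simple closed curve $\Gamma(t)$ divides $\mathcal M$ into regions $\Omega_1,\Omega_2$. Let $s$ be arclength and $\tau$ the unit tangent, oriented so that $n=i\tau$ points into $\Omega_2$. Define $\kappa$ by $\tau_s=\kappa n$, and let $v$ be the normal velocity. The Muskat problem with surface tension is

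$$
\begin{aligned}
&\mu_ju_j=-\nabla p_j,\quad \operatorname{div}u_j=0&&\text{in }\Omega_j,\\
&p_2-p_1=\sigma\kappa+G,\quad v=u_1\cdot n=u_2\cdot n&&\text{on }\Gamma,
\end{aligned}\tag{1.1}
$$

with $u_j$ square integrable. Here $\sigma,\mu_1>0$, $\mu_2\ge0$, and $G$ is a linear function on $\mathcal M$ representing gravity. If $\mu_2=0$, we set $p_2=0$ and omit $u_2$. This is the one-phase Hele-Shaw problem.

Matioc [M] studies (1.1) for graphs on the cylinder. He proves well-posedness, smoothing, a blow-up criterion and stability results. His theorems, and later well-posedness theorems such as [CHN], leave open whether the flow can change the topology of the fluids in finite time.

### Previous results

The question of finite-time pinch-off goes back to [CD+, DG+, GPS]. It has mostly been studied for the lubrication model of a thin neck of half-width $h$,

$$h_t+(hh_{xxx})_x=0.\tag{1.2}$$

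There is extensive numerical and formal evidence for pinch-off in (1.2) [DG+, BB+, ABB, KB, DD+], and numerical evidence for (1.1) [Al]. The closest rigorous results are the following.

* Constantin, Elgindi, Nguyen and Vicol [CENV] proved that (1.2), forced through its boundary conditions, pinches off in finite *or infinite* time.
* For $h_t+(h^nh_{xxx})_x=0$, Beretta, Bertsch and Dal Passo [BBD] proved forced finite-time rupture for $n<1/2$. Hilder and Jansen [HJ] recently proved unforced rupture for an open class of even data when $0<n<1$. The Hele-Shaw exponent $n=1$ is the borderline case excluded there.
* Without surface tension and with equal viscosities, Gancedo and Strain [GS] showed that interfaces cannot touch while the curvature stays controlled. Splashes do occur in the one-phase problem without surface tension [CCFG], but there the closing gap contains no fluid.

To our knowledge, finite-time pinch-off has not been proved for either (1.1) or (1.2).

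### Main results

A *contact curve* is a smooth immersed closed curve $\Gamma_*\subset\mathcal M$ that is embedded except for one nondegenerate self-tangency. In suitable Euclidean coordinates $z=x+iy$ centred at that point, it consists locally of two graphs $y=h_*^\pm(x)=O(x^2)$ with

$$h_*:=\tfrac12(h_*^+-h_*^-)=a_*x^2+O(x^3),\qquad a_*>0 .$$

For embedded curves near $\Gamma_*$, we take $\Omega_1$ to be the phase between the two graphs. We write $\operatorname{gap}(t)$ for the distance between the graphs.

**Theorem 1.** *Let $\sigma,\mu_1>0$, $\mu_2\ge0$ and $G$ be arbitrary, and let $\Gamma_*$ be a contact curve. If $\mu_2=0$, assume that $h_*^-=-h_*^+$ near $0$. Then every $C^2$-neighbourhood of $\Gamma_*$ contains a nonempty set of smooth embedded curves, open in the $C^5$ topology, whose solutions of (1.1) have the following properties.*

1. *The maximal time $T$ of smooth existence is finite. As $t\uparrow T$, $\Gamma(t)$ converges in $C^2$ to a curve with exactly one double point, which is a tangency.*

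2. *The sum $K$ of the curvatures of the two limiting arcs at that point is positive, and*
$$\operatorname{gap}(t)=\Big(\frac{2\pi\sigma K^2}{\mu_1}+o(1)\Big)\frac{T-t}{\log^2(T-t)}\qquad\text{as }t\uparrow T .$$

3. *The curvature is uniformly bounded, but $\|\kappa(t)\|_{C^\gamma}\to\infty$ for every $\gamma\in(0,1)$. Moreover, $\|u_1(t)\|_\infty\gtrsim (T-t)^{-1/2}|\log(T-t)|^{-1}$.*

For example, take $\Gamma_*=\{y^2=x^4(1-x^2)\}$ and $\mu_2=G=0$. Then a simply connected drop pinches off under surface tension alone. Taking instead an overturned periodic wave gives a two-phase splash in the physical setting of [M], for either ordering of the densities.

The symmetry assumed when $\mu_2=0$ concerns only $\Gamma_*$, not the solutions. Our initial necks are thin and suitably prepared. We do not claim that every thin neck breaks.

**Theorem 2.** *Let $h_*\ge0$ be smooth and periodic, with exactly one zero per period, at which $h_*''>0$. Every $C^2$-neighbourhood of $h_*$ contains a nonempty $C^5$-open set of smooth positive data whose solutions of (1.2) rupture at a finite time $T$. The solution converges in $C^2$ as $t\uparrow T$, the limit has a single zero $X_T$ per period, and*

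$$\min_x h(x,t)\sim 4\pi\,h_{xx}(X_T,T)^2\,\frac{T-t}{\log^2(T-t)},\qquad h_{xx}(X_T,T)>0 .$$

### The mechanism

Near the neck, $h\approx m+ax^2$. Put $c=-\dot m$ and $L=\log(1/m)$. When $c$ is small, the neck length $\sqrt m$ is much smaller than the diffusive length $\rho\simeq\sqrt{m/c}$.

An energy estimate for the time-differentiated equation shows that the flux is nearly affine up to scale $\rho$. Testing against an explicit solution of a backward adjoint equation then gives

$$\frac{dc}{dL}\approx-\frac{c^{3/2}}{2\sqrt\pi\,a}.$$

So $c$ decays only like $L^{-2}$, which is too slow to prevent contact. The closing speed and the rescaled flux *through* the neck form one complex quantity and are damped at the same rate. This is why no symmetry is needed.

The inner profile $hh_{xxx}\approx cx$ is that of [BB+, KB, HJ]. Projection on an adjoint mode is standard in modulation theory; see [HJ], and [RS], where the same rate occurs for harmonic map flow. Our elliptic estimates use Rellich identities, as does [M].

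## 2. Set-up

We rescale time by $\sigma/\mu_1$, so that $\sigma=\mu_1=1$, and write $\mu=\mu_2$. For $f$ on $\Gamma$, let $f_j$ be its bounded harmonic extension to $\Omega_j$. Put

$$\Lambda_1f=\partial_nf_1,\quad \Lambda_2f=-\partial_nf_2,\quad \Lambda=\Lambda_1+\mu\Lambda_2,\quad \mathcal D_j(f)=\langle\Lambda_jf,f\rangle=\int_{\Omega_j}|\nabla f_j|^2 .$$

Write $u_j=(\partial_y\psi_j,-\partial_x\psi_j)$, where the stream functions have a common trace $\psi$. Differentiating the pressure jump along $\Gamma$ shows that (1.1) is equivalent to

$$v=-\psi_s,\qquad \Lambda\psi=(\kappa+G)_s .\tag{2.1}$$

We use the standard local theory in the following form.

**Local theory.** *A smooth embedded curve generates a unique smooth solution on a maximal interval $[0,T)$. If $T<\infty$, then $\Gamma(t)$ cannot converge in $C^2$ to an embedded curve with $\kappa$ bounded in $H^2$.*

Indeed, $\Lambda_j=|\partial_s|$ up to lower-order terms. For normal graphs over a smooth curve, (2.1) is therefore a quasilinear parabolic equation of order three, and Amann's theory [Am, §12] applies. See [ES, PS, M], and [A] for periodic curves that are not graphs. Different outer boundary conditions change $\Lambda$ only by a smoothing operator.

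### Notation in the neck

Distances between curves are measured in constant-speed parametrizations. Fix $r>0$ small and then $\delta>0$ small, depending on $\Gamma_*$. Call a smooth embedded curve *admissible* if its $C^2$-distance from $\Gamma_*$ is at most $\delta$.

In the square $|x|,|y|<3r$, an admissible curve consists of two graphs $\Gamma^\pm=\{y=h^\pm(x)\}$ with $|h_x^\pm|\le\frac12$. The region between them is *the neck*. The half-width $h=\frac12(h^+-h^-)$ satisfies $a_*\le h_{xx}\le3a_*$. It has its minimum $m>0$ at a point $X$ with $|X|\le r/4$.

The geometry of $\Omega_1$ is uniformly controlled away from the origin. The region $\Omega_2$ contains a one-sided collar of $\Gamma$ of uniform width. Fix a cutoff $\zeta(x)$ equal to $1$ on $[-r,r]$ and supported in $(-2r,2r)$. Set

$$\ell=\sqrt m,\quad L=\log\frac1m,\quad a=\tfrac12h_{xx}(X),\quad \theta=h^\pm_x(X),\quad \nu=\sqrt{1+\theta^2},\quad\lambda=\sqrt{m/a}.$$

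Let $d=(m+(x-X)^2)^{1/2}$ on the closed neck, and $d=1$ elsewhere. Then

$$h\simeq d^2,\qquad |h_x^\pm-\theta|\lesssim d,\qquad \int d^{-k}\,dx\lesssim\ell^{1-k}\quad(k>1).$$

For $f$ on $\Gamma$, let $f^\pm(x)$ be its values on $\Gamma^\pm$, and let $[f]=\frac12(f^+-f^-)$. The half-flux is $q=[\psi]$. Since $h_t^\pm=-\psi_x^\pm$, we have exactly

$$h_t=-q_x,\qquad \dot m=-c,\quad\text{where } c:=q_x(X).\tag{2.2}$$

The norm $\|\cdot\|$ is the $\mathrm L^2$ norm on $\Gamma$ or on $(-3r,3r)$. We write $O_2(N)$ for a function with $\|\cdot\|\lesssim N$. Implicit constants may depend on $\Gamma_*,\mu,G$ and the number $M$ introduced below. They never depend on $m$ or on time.

## 3. Elliptic estimates in a thin neck

We use two identities. Let $w_1=d^{-2}$ and $w_2=1$. Extend $\tau$ to a bounded, compactly supported Lipschitz function $\mathcal T$ on $\overline{\Omega_j}$ with $|\nabla\mathcal T|\lesssim w_j$. In the neck, do this by linear interpolation in $y$.

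Apply Stokes' theorem to $F^2\mathcal T^{2k-1}dz$, and use $|F|^2=2(\operatorname{Re}F\tau^k)^2-\operatorname{Re}\big((F\tau^k)^2\big)$. For complex-valued $F$ and $k=1,2$, this gives the Rellich inequality

$$\|F\|^2\lesssim\|\operatorname{Re}(F\tau^k)\|^2+\int_{\Omega_j}\big(w_j|F|^2+w_j^{-1}|\bar\partial F|^2\big).\tag{3.1}$$

If $F$ is holomorphic in $\Omega_j$, decays at infinity, and $F\tau^k=\xi-i\eta$ on $\Gamma$, then Stokes' theorem for $\bar F\,dF$ gives

$$\int_{\Omega_j}|F'|^2=(-1)^{j-1}\int_\Gamma\Big(\xi\eta_s+\frac k2\kappa|F|^2\Big).\tag{3.2}$$

The holomorphic function $A_j=\partial_xf_j-i\partial_yf_j$ satisfies

$$A_j\tau=f_s-i\partial_nf_j,\qquad A_j'\tau^2=(f_{ss}-\kappa\partial_nf_j)-i(\partial_s\partial_nf_j+\kappa f_s).\tag{3.3}$$

**Lemma 3.** *Let $\Gamma$ be admissible and $f$ smooth.*

**(a)** *We have $\|[f]/d\|^2\lesssim\mathcal D_1(f)$. Cut $\Gamma$ into two arcs at the points of $\Gamma^\pm$ over $X$. There is a function $f_0$, constant on each arc, with $\|f-f_0\|^2\lesssim\mathcal D_1(f)$. Also $\inf_{k\in\mathbb R}\|f-k\|^2\lesssim\ell^{-1}\mathcal D_1(f)$.*

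**(b)** *$\mathcal D_2(f)\simeq\|f\|_{\dot H^{1/2}}^2$ and $\mathcal D_1(f)\lesssim\|f\|_{\dot H^{1/2}}^2+\|[f]/d\|^2$.*

**(c)** *With $U=[f]/h$ in the neck, and $\zeta U$ extended by zero,*
$$\|\nabla f_1-\zeta U\,(-\theta,1)\|\lesssim N:=\|f_s\|+\|[f]/d\| .$$

**(d)** *$\|\Lambda_2f\|\lesssim\|f_s\|$ and $\|\Lambda_2f\|_{H^1}\lesssim\|f_s\|_{H^1}$. Moreover,*
$$\|\Lambda_1f\|_{H^1}\lesssim\ell^{-1}\big(\|f_s\|_{H^1}+\|\Lambda_1f\|\big).$$

*Proof.* (a) Let $\bar f(x)$ be the average of $f_1$ over the vertical section of the neck. Cauchy–Schwarz on these sections gives

$$\|(f^\pm-\bar f)/d\|^2+\|d\,\bar f_x\|^2\lesssim\mathcal D_1(f).$$

This implies the first claim.

The section $x=X$ splits $\Omega_1$ into two pieces. In each, the usual trace and Poincaré inequalities control $f$ and $\bar f$, modulo one constant, outside the part $|x|<r$ of the neck. Hardy's inequality

$$\int_X^{2r}g^2\lesssim\int_X^{2r}(x-X)^2g_x^2+\int_r^{2r}g^2$$

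and its mirror image extend this control up to $X$. The two constants differ by at most $C\mathcal D_1(f)^{1/2}+\int|\bar f_x|\lesssim\ell^{-1/2}\mathcal D_1(f)^{1/2}$.

(b) The first claim is the trace theorem in the collar. For the second, by Dirichlet's principle and a partition of unity, we need only construct an extension in the neck. We may assume that $f$ has mean zero.

Let $F^\pm$ be $H^1$ extensions of $f|_{\Gamma^\pm}$ to the square, with norms $\lesssim\|f\|_{H^{1/2}}$. Use the function $F^-+\frac{y-h^-}{2h}(F^+-F^-)$. Cauchy–Schwarz on vertical sections gives the required bound

$$\iint_{\rm neck} h^{-2}|F^+-F^-|^2\lesssim\int\frac{[f]^2}{h}+\iint\big(|\nabla F^+|^2+|\nabla F^-|^2\big).$$

(c) Put $g=|f_x^+|+|f_x^-|+|[f]|/d$. Then $\|g\|\lesssim N$ and $|U_x|+|(\zeta U)_x|\lesssim g/h$. By (b), $\mathcal D_1(f)\lesssim N^2$.

In the neck, the function $w=f_1-f^--(y-h^-)U$ vanishes on $\Gamma^\pm$, and

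$$\nabla f_1=U(-\theta,1)+\nabla w+O(g),\qquad \int w^2\,dy\le h^2\int w_y^2\,dy .$$

Let $I=\iint\zeta^2|\nabla w|^2/h$, and test $\Delta f_1=0$ against $\zeta^2w/h$.

* The term $\nabla w$ contributes at least $(1-\sup|h_x|)I-CN^2$. Here we use $d\simeq1$ on the support of $\zeta'$.
* The term $U(-\theta,1)$ contributes $\theta\iint U_x\zeta^2w/h=O(NI^{1/2})$.
* The term $O(g)$ contributes $O(NI^{1/2}+N^2)$.

Hence $I\lesssim N^2$. It follows that $F=A_1+\zeta U(\theta+i)$ satisfies

$$\int_{\Omega_1}\big(d^{-2}|F|^2+d^2|\bar\partial F|^2\big)\lesssim N^2,\qquad \operatorname{Re}(F\tau)=f_s+O(d|\zeta U|)=O_2(N).$$

Now apply (3.1) with $k=1$.

(d) The first bound is (3.1) for $F=A_2$, together with (b). Next, (3.2) with $F=A_j$ and $k=1$ gives, after an integration by parts,

$$\int_{\Omega_j}|A_j'|^2\lesssim\|f_s\|_{H^1}^2+\|\Lambda_jf\|^2 .$$

Apply (3.1) with $F=A_j'$ and $k=2$, and use (3.3) and $w_1\le\ell^{-2}$. ∎

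The next lemma is the lubrication approximation, with an error uniform in $m$.

**Lemma 4.** *Let $\Gamma$ be admissible, let (2.1) hold, and let $\|v\|\le2M$. Then $\|q/d\|\lesssim1$. Both $\Lambda_1\psi$ and $\kappa_s$ equal $\pm\nu q/h+O_2(1)$ on $\Gamma^\pm$, and are $O_2(1)$ on the rest of $\Gamma$. Finally,*

$$h_{xxx}=\nu^5\frac qh+O_2(1).\tag{3.4}$$

*Proof.* By Lemma 3(a),

$$\|q/d\|^2\lesssim\langle\Lambda\psi,\psi\rangle=\int_\Gamma(\kappa+G)v\lesssim1 .$$

In particular $d\,q/h=O_2(1)$. On $\Gamma^\pm$ we have $n=\pm(-\theta,1)/\nu+O(d)$. The claims about $\Lambda_1\psi$ and $\kappa_s$ therefore follow from Lemma 3(c),(d) and (2.1). For (3.4), use $h^\pm_{xxx}=(1+(h_x^\pm)^2)^2\kappa_s+O(1)$ and $1+(h_x^\pm)^2=\nu^2+O(d)$. ∎

## 4. A criterion for pinch-off

Define

$$E=\|v_s\|^2,\qquad Z=c-i\,\frac{q(X)}{\lambda},\qquad \beta=\frac{16\pi a_*^2}{L^2}.$$

**Proposition 5.** *For every $M\ge1$ there is $\epsilon_0>0$ with the following property. Suppose an admissible curve $\Gamma_0$ has $m=\epsilon\le\epsilon_0$ and satisfies*

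$$
\begin{gathered}
\operatorname{dist}_{C^2}(\Gamma_0,\Gamma_*)\le M/L,\qquad |\kappa_s|\le M(1+L^{-2}d^{-1}),\\
\|v\|\le M,\qquad E\le ML^{-6}\ell^{-1},\qquad |Z-\beta|\le ML^{-3}.
\end{gathered}\tag{H}
$$

*Then its solution has properties 1–3 of Theorem 1, and $T\lesssim\epsilon\log^2\epsilon$.*

The proof is a bootstrap argument. Suppose that on an interval $[0,t_1]\subset[0,T)$,

$$\Gamma(t)\text{ is admissible},\qquad\|v\|\le2M,\qquad E\le L^{-4}\ell^{-1},\qquad|Z-\beta|\le\beta/2 .\tag{B}$$

In Steps 1–6 we improve all four conditions strictly. In these steps, $o(1)$ denotes a quantity that tends to zero with $\epsilon$, uniformly in $t\le t_1<T$. We write $L_0=L(0)$.

By (B), $c\simeq L^{-2}$ and $|q(X)|\lesssim L^{-2}\ell$. So $m$ decreases, and $L$ can serve as the time variable:

$$dt=\frac mc\,dL\simeq L^2\ell^2\,dL .\tag{4.1}$$

We have $\|q_{xx}\|\lesssim E^{1/2}+1$. Since $v$ has mean zero, $\|v\|_\infty^2\le2\|v\|E^{1/2}$. Hence

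$$|q_x|\lesssim L^{-2}(d/\ell)^{1/2},\qquad|q|\lesssim L^{-2}d\,(d/\ell)^{1/2},\qquad\|v\|_\infty\lesssim L^{-1}\ell^{-1/4}.\tag{4.2}$$

As $\int d^{-1}dx\lesssim L$, we get $\|q/h\|\lesssim\ell^{-1/2}$. Lemmas 4 and 3(d) then give

$$\|v_s\|+\|\kappa_s\|+\|\Lambda_j\psi\|\lesssim\ell^{-1/2},\qquad\|\Lambda_j\psi\|_{H^1}\lesssim\ell^{-3/2},\qquad\|\Lambda_j\psi\|_\infty\lesssim\ell^{-1}.\tag{4.3}$$

### Step 1. The energy estimate

For functions on $\Gamma$, a dot or $D_t$ denotes the time derivative along normal trajectories. Recall that

$$D_t\,ds=-\kappa v\,ds,\quad \dot n=-v_s\tau,\quad\dot\kappa=v_{ss}+\kappa^2v,\quad\partial_sD_t=(D_t-\kappa v)\partial_s .$$

In particular,

$$\partial_s\dot\psi=-\dot v+\kappa v^2.\tag{4.4}$$

The harmonic function $\partial_t\psi_j$ has trace $\dot\psi-g_j$, where $g_j=v\,\partial_n\psi_j$. Harmonicity gives $\partial_n^2\psi_j=-\psi_{ss}+\kappa\partial_n\psi_j$, and therefore

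$$(D_t-\kappa v)\partial_n\psi_j=\partial_n\partial_t\psi_j+(v^2)_s .$$

Applying $D_t-\kappa v$ to (2.1) yields

$$\Lambda\dot\psi=\Lambda_1g_1+\mu\Lambda_2g_2+(v_{ss}+P)_s,\qquad P=\kappa^2v+v\,\partial_nG-(1-\mu)v^2 .$$

Pair this with $\dot\psi$ and use (4.4). With $D=\langle\Lambda\dot\psi,\dot\psi\rangle$, we obtain

$$\tfrac12\dot E+D=\langle\Lambda_1g_1+\mu\Lambda_2g_2,\dot\psi\rangle+\langle P_s,\dot\psi\rangle+\int_\Gamma\Big(v_s(\kappa v^2)_s+\tfrac12\kappa vv_s^2\Big).\tag{4.5}$$

By (4.2) and (4.3), the last integral is $O(\ell^{-3/2})$ and $\|P_s\|\lesssim\ell^{-3/4}$. Lemma 3(a) then gives $|\langle P_s,\dot\psi\rangle|\lesssim\ell^{-5/4}D^{1/2}$. The same bounds give

$$\|g_j\|_{\dot H^{1/2}}^2\le\|g_j\|\,\|\partial_sg_j\|\lesssim\ell^{-3/4}\ell^{-7/4}=\ell^{-5/2}.$$

On $\Gamma^\pm$ we have $v=\mp\psi_x^\pm/\nu+O(d|v|)$. Lemma 4 therefore gives $[g_1]=-qq_x/h+O_2(\ell^{-1/4})$. By (4.2),

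$$\|[g_1]/d\|^2\lesssim\int\frac{q^2q_x^2}{d^6}\,dx+\ell^{-5/2}\lesssim L^{-8}\ell^{-3}.\tag{4.6}$$

Lemma 3(b) now shows that $\mathcal D_j(g_j)\lesssim L^{-8}\ell^{-3}$. Using Cauchy–Schwarz for the forms $\mathcal D_j$ in (4.5), we conclude that

$$\dot E+D\le CL^{-8}\ell^{-3}.\tag{4.7}$$

Integrate using (4.1), $\ell=e^{-L/2}$ and (H). This gives

$$E\lesssim L^{-6}\ell^{-1},\qquad\|q_{xx}\|\lesssim L^{-3}\ell^{-1/2},\tag{4.8}$$

which improves the third condition in (B).

Next multiply (4.7) by the decreasing function $L^4\ell$ and integrate. Since $L^{-4}\ell^{-2}dt\simeq L^{-2}dL$, we find $\int_t^{t_1}L^4\ell D\lesssim1/L(t)$. Young's inequality gives

$$\int_t^{t_1}S\,dt'\lesssim\frac1{L(t)},\qquad\text{where } S:=\ell^{-1/2}D^{1/2}+L^{-4}\ell^{-2}.\tag{4.9}$$

### Step 2. The neck barely moves

By (2.2), (4.1) and (4.8),

$$\|h_x(t)-h_x(t_1)\|\le\int_t^{t_1}\|q_{xx}\|\,dt'\lesssim (L^{-1}\ell^{3/2})(t).$$

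The difference $h_x(t)-h_x(t_1)$ is uniformly Lipschitz, so its supremum is $\lesssim(L^{-1}\ell^{3/2})^{2/3}$. Evaluate it at $X(t_1)$ and use $h_{xx}\ge a_*$.

In Steps 3–6 we translate $x$ so that $X(t_1)=0$. The result is then

$$|X(t)|\lesssim L^{-2/3}\ell,\qquad d^2\simeq m+x^2\quad\text{in the neck}.\tag{4.10}$$

### Step 3. The bound on $\|v\|$

Let $\chi_0$ be smooth with values in $[0,1]$, zero on $[-1,1]$ and one outside $[-2,2]$. Put $\chi=\chi_0(x/\sqrt\ell)$ on $\Gamma^\pm$, and $\chi=1$ on the rest of $\Gamma$. By (4.2),

$$\int_{\Gamma^\pm\cap\{|x|\le2\sqrt\ell\}}v^2\lesssim L^{-2},\qquad|\dot\chi|\lesssim L^{-2}\ell^{-2},\qquad\|(\chi v)_s\|\lesssim\ell^{-1/2}.$$

By (4.4),

$$\frac d{dt}\int_\Gamma\chi v^2=\int_\Gamma(\dot\chi v^2+\chi\kappa v^3)+2\int_\Gamma(\chi v)_s\dot\psi .$$

The function $\chi v$ vanishes at the two cut points of Lemma 3(a). So we may subtract from $\dot\psi$ a different constant on each arc, and the right side is $O(S)$. By (4.9), $\|v(t_1)\|^2\le M^2+C/L_0$. This improves the second condition in (B).

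### Step 4. A modulus of continuity for the curvature

At fixed $x$ we have $q_t=[\dot\psi]+O(\|v\|_\infty^2)$. Lemma 3(a) gives $\|q_t/d\|\lesssim D^{1/2}+\ell^{-1}$. For $0<R\le r$, put

$$I(t)=\int_{|x|<R}\frac{|q|}{m+x^2}\,dx .$$

Then, almost everywhere in time,

$$|\dot I|\lesssim\ell^{-1/2}\|q_t/d\|+c\int\frac{|q|}{d^4}\,dx\lesssim S .$$

Whenever $\ell\ge R$, (4.2) gives $I\lesssim L^{-2}(R/\ell)^{1/2}\lesssim1/|\log R|$. If $\ell(0)<R$, then (H) and Lemma 4 give $I(0)\lesssim L_0^{-1}+R^{1/2}\lesssim1/|\log R|$.

Integrate $\dot I$ from the last time in $[0,t_1]$ at which $\ell\ge R$, or from $0$ if there is none. By (4.9), $I(t_1)\lesssim1/|\log R|$.

By Lemma 4, at time $t_1$ the integral of $|\kappa_s|$ over $\Gamma^\pm\cap\{|x|<R\}$ is $\lesssim1/|\log R|$. On the rest of $\Gamma$ we have $\kappa_s=O_2(1/R)$. Choosing $R=|s-s'|^{1/4}$ gives

$$|\kappa(s)-\kappa(s')|\lesssim\frac1{|\log|s-s'||}\qquad\text{for small }|s-s'| .\tag{4.11}$$

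The same argument applies at every earlier time.

Now $\int_0^{t_1}\|v\|_\infty\,dt=o(1)$ and $D_t\,ds=-\kappa v\,ds$. So the constant-speed parametrizations of $\Gamma(t)$ and $\Gamma_0$ are $o(1)$-close in $C^0$. Their second derivatives are equicontinuous by (4.11), so they are $o(1)$-close in $C^2$. This improves the first condition in (B). It also shows that

$$a=a_*+o(1),\qquad\nu=1+o(1).\tag{4.12}$$

### Step 5. The adjoint mode

For $\operatorname{Im}z\ge0$ define

$$\Phi(z)=\int_0^\infty p^{-4}e^{-1/(4p^2)}e^{ipz}\,dp .$$

This function is holomorphic in the open upper half-plane. The functions $\Phi,\Phi',\Phi''$ are bounded and continuous up to the real axis. Integration by parts in $p$ shows that, for $|z|\ge1$, all derivatives decay faster than any power of $|z|$. One such integration by parts gives the differential equation below, and the two values are Gaussian integrals in $1/p$:

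$$2z\,\Phi''''=\Phi',\qquad\Phi(0)=2\sqrt\pi,\qquad\Phi'(0)=2i .$$

Put $\alpha=a/\nu^5$, and define $\rho(t)>0$ by

$$\rho(t)^2=\frac{\alpha m}{c}(t_1)+\int_t^{t_1}\alpha\,dt' .$$

By (4.1), $\rho\simeq L\ell$. Write $\hat x=x/\rho$. On the real line, in the sense of distributions,

$$\partial_t\Phi(\hat x)=\frac{\alpha x}{2\rho^3}\Phi'(\hat x),\qquad\partial_x^4\Phi(\hat x)=\frac{\Phi'(\hat x)}{2\rho^3\,(x+i0)}.$$

Define

$$B(t)=\int\zeta\,\Phi(\hat x)\,h_{xxx}\,dx .$$

We use (3.4) and $\partial_th_{xxx}=-q_{xxxx}$. Terms containing derivatives of $\zeta$ are $O(1)$ after all derivatives are moved off $q$. Therefore

$$B=\nu^5J_1+O(\rho^{1/2}),\qquad\dot B=\frac{J_2}{2\rho^3}+O(\rho^{-3/2}),\tag{4.13}$$

where

$$J_1=\int\zeta\,\Phi(\hat x)\frac qh\,dx,\qquad J_2=\int\zeta\,\Phi'(\hat x)\,q\,\Big(\frac{ax}h-\frac1{x+i0}\Big)dx .$$

We compare $h$ and $q$ with

$$\bar h=a\big((x-X)^2+\lambda^2\big),\qquad\bar q=q(0)+q_x(0)x .$$

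By (3.4) and (4.2), $|h_{xx}-2a|\lesssim L^{-2}(d/\ell)^{1/2}$. Together with (4.8), (4.10) and $\rho\simeq L\ell$, this gives

$$
\begin{aligned}
\Big|\frac1h-\frac1{\bar h}\Big|&\lesssim\frac{L^{-3/2}(1+|\hat x|)}{d^2},&\qquad|q-\bar q|&\lesssim L^{-5/2}|x|\,|\hat x|^{1/2},\\
\Big|\frac{ax}{\bar h}-\frac1x\Big|&\lesssim\frac{\ell}{|x|\,d},&|q|&\lesssim L^{-2}d\,(1+|\hat x|).
\end{aligned}
$$

We now make three replacements in turn.

* Replacing $h$ by $\bar h$ changes $J_1$ by $O(L^{-7/2}\log L)$. It changes $J_2$ by $O(L^{-7/2}\rho)=O(L^{-5/2}\ell)$.
* Replacing $q$ by $\bar q$ changes $J_1$ by $O(L^{-5/2})$ and $J_2$ by $O(L^{-5/2}\ell)$. The Dirac part of $(x+i0)^{-1}$ is unaffected, because $q(0)=\bar q(0)$.
* Replacing $\zeta$ by $1$ costs less than any power of $\rho$.

The resulting integrals can be computed by residues in the upper half-plane. The only pole there is $z_0=X+i\lambda$. Hence

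$$J_1=\frac\pi{a\lambda}\,\bar q(z_0)\,\Phi\Big(\frac{z_0}\rho\Big)+O(L^{-5/2}),\qquad J_2=\frac{\pi z_0}\lambda\,\bar q(z_0)\,\Phi'\Big(\frac{z_0}\rho\Big)+O(L^{-5/2}\ell).$$

By (4.8) and (4.10),

$$\bar q(z_0)=i\lambda\big(Z+O(L^{-3})\big),\qquad z_0/\lambda=i+O(L^{-2/3}),\qquad z_0/\rho=O(L^{-1}).$$

Set $b=B/(2i\pi^{3/2})$ and recall that $|Z|\simeq L^{-2}$. Then (4.13) becomes

$$b=\frac Z\alpha\big(1+O(L^{-1/2})\big),\qquad\dot b=-\frac{\lambda Z}{2\sqrt\pi\,\rho^3}\big(1+O(L^{-1/2})\big).\tag{4.14}$$

### Step 6. The law for the closing speed

By (4.1) and (4.14),

$$\frac1b\frac{db}{dL}=-\frac{\alpha\lambda m}{2\sqrt\pi\,c\rho^3}+O(L^{-3/2}).\tag{4.15}$$

The main term is real and has size $\simeq1/L$. Taking imaginary parts and using (H), we find

$$|\arg b|+|\arg Z|\lesssim L_0^{-1/2}.\tag{4.16}$$

Let $b_1=\operatorname{Re}b$, so that $b_1\simeq|b|$. Then $b_1$ also satisfies (4.15), and $c=\alpha b_1(1+O(L^{-1/2}))$. Consequently

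$$\frac d{dt}\frac m{b_1}=-\frac c{b_1}\Big(1+\frac{d\log b_1}{dL}\Big)=-\alpha\big(1+O(L^{-1/2})\big).$$

Integrate from $t$ to $t_1$ and compare with the definition of $\rho$. Since $L$ increases, we get $\rho^2=(m/b_1)(1+O(L^{-1/2}))$. Substituting this into (4.15) gives

$$\frac d{dL}\,b_1^{-1/2}=\frac1{4\sqrt{\pi a}}+O(L^{-1/2}).$$

Integrating and using (H) at time zero, we obtain

$$\sqrt{\frac\alpha c}\,(t_1)=\frac{L_0}{4\sqrt{\pi a_*}}+\int_{L_0}^{L(t_1)}\frac{dL}{4\sqrt{\pi a}}+O\big(L(t_1)^{1/2}\big).\tag{4.17}$$

By (4.12), this says that $c=(1+o(1))\beta$ at $t_1$. By (4.16), $Z=(1+o(1))\beta$ as well. This improves the last condition in (B).

### Step 7. Conclusion

For small $\epsilon$, (B) holds strictly at $t=0$. By continuity and Steps 1–6, it holds on all of $[0,T)$. By (4.1), $T\lesssim\epsilon\log^2\epsilon$.

Since $\|v\|_\infty$ is integrable in time, the argument of Step 4 shows that $\Gamma(t)$ converges in $C^2$ as $t\uparrow T$. Suppose $m$ had a positive limit. Then the limit curve would be embedded, and $\kappa$ would be bounded in $H^2$ by (2.1) and (4.3). This contradicts the local theory, so $m\to0$. The limiting half-width is strictly convex and therefore has exactly one zero. This proves property 1.

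Let $a_T,\nu_T$ be the limits of $a,\nu$. Letting $t_1\uparrow T$ in (4.17) gives $-\dot m\sim16\pi a_T^2\nu_T^{-5}L^{-2}$. Integration yields

$$m\sim\frac{16\pi a_T^2}{\nu_T^5}\,\frac{T-t}{\log^2(T-t)}.\tag{4.18}$$

The closest points of $\Gamma^\pm$ lie in $|x-X|\lesssim\ell$, where both slopes are $\theta+O(\ell)$. Hence $\operatorname{gap}\sim2m/\nu_T$. Since $K=4a_T/\nu_T^3$, property 2 follows on undoing the rescaling of time.

The quotient $q/h$ is the vertical average of the $x$-component of $u_1$. By (4.8), $q(X+\ell)-q(X-\ell)\simeq L^{-2}\ell$. Therefore $\|u_1\|_\infty\gtrsim L^{-2}/\ell$, which is the stated lower bound.

Finally, integrate by parts once in the definition of $B$ and subtract $h_{xx}(0)$. At time $t_1$ this gives $L^{-2}\simeq|B|\lesssim(L\ell)^\gamma\|h_{xx}\|_{C^\gamma}$. So $\|\kappa\|_{C^\gamma}\to\infty$. This proves property 3 and the proposition. ∎

## 5. Initial data and proof of Theorem 1

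We construct curves satisfying (H) with $M$ independent of $\epsilon$. Let $L=\log(1/\epsilon)$ and $\Pi(x)=\epsilon+a_*x^2$. Define $\phi$ by

$$\phi''=\frac\beta{2a_*}\log\Pi,\qquad\phi(0)=\epsilon,\qquad\phi'(0)=0 .$$

Let $\Gamma^\epsilon$ be obtained from $\Gamma_*$ by setting $h^\pm=h_*^\pm\pm\zeta\phi$.

We have $|\phi''|\lesssim1/L$ and $\phi'''=\beta x/\Pi$. So for small $\epsilon$ the curve is admissible, with $X=\theta=0$ and $m=\epsilon$, and the first line of (H) holds. Away from the origin the curves are uniformly smooth. The main task is to prove

$$\|v\|\lesssim1,\qquad\|v_s\|\lesssim L^{-3}\ell^{-1/2}.\tag{5.1}$$

### An approximate complex potential

Write $f=O^*(g)$ if $|\partial_x^kf|\lesssim g\,d^{-k}$ on $|x|\le r$ for $0\le k\le3$. Put

$$\gamma_*=\tfrac14(h_*^++h_*^-)''(0),\qquad W(z)=z-i\gamma_*z^2,\qquad\Psi_0=\frac\beta{2a_*}\log\Pi(W(z)).$$

Since $\phi-\epsilon=O^*(d^2/L)$, on $\Gamma^\pm$ we have

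$$\operatorname{Re}W=x+O^*(d^3),\qquad\operatorname{Im}W=\pm\Pi(x)+O^*(d^2/L+d^3).$$

The function $\phi''$ extends holomorphically to a disc of radius $\simeq d$ about $x$. There its derivatives of order $k\ge1$ are $O(L^{-2}d^{-k})$. As $r$ is small, $\Psi_0$ is holomorphic in the part $|x|\le r$ of the neck.

Taylor's formula about $x$, and the formula for the curvature of a graph, give on $\Gamma^\pm$

$$
\begin{aligned}
\operatorname{Re}\Psi_0&=\phi''+O^*(d^2),\\
\operatorname{Im}\Psi_0&=\pm\beta x+O^*(L^{-3}d+d^2),\\
\kappa&=\phi''\pm(h_*^\pm)''+O^*(d^2).
\end{aligned}\tag{5.2}
$$

Thus, near the origin, $\kappa-\operatorname{Re}\Psi_0$ has two bounded derivatives, and $\partial_s\operatorname{Im}\Psi_0$ satisfies the bounds required of $v$ in (5.1).

The curvature is also bounded in $H^{1/2}$. Indeed, $\log\Pi$ is the trace of $\log(\epsilon+a_*|z|^2)$, whose local $H^1$ norm is $O(L^{1/2})$.

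### Proof of (5.1) when $\mu>0$

**Lemma 6.** *Let $\mu>0$. For mean-zero $f$ on $\Gamma^\epsilon$ and $k=0,1$, we have $\|f\|_{H^{k+1}}\lesssim\|\Lambda f\|_{H^k}$, uniformly in $\epsilon$.*

*Proof.* By interpolation for the operator $\Lambda^{-1}$, it suffices to prove the estimate for $k=-\frac12$ and $k=\frac32$. The first case follows from $\langle\Lambda f,f\rangle\ge\mu\mathcal D_2(f)$ and Lemma 3(b).

For the second, put $N=\|\Lambda f\|_{H^{3/2}}+\|f\|_{H^2}$ and write $A_j'\tau^2=\xi_j-i\eta_j$. By Lemma 3(d) and $\partial_nf_1=\Lambda f+\mu\partial_nf_2$, we have $\|\partial_nf_j\|_{H^1}\lesssim N$.

Since $H^{1/2}\cdot H^1\subset H^{1/2}$, formula (3.3) shows that $\xi_j-f_{ss}$ and $\eta_1-\mu\eta_2$ are $O(N)$ in $H^{1/2}$. Let $Y=\|\xi_2\|_{H^{1/2}}+\|\eta_2\|_{H^{1/2}}$. Add the identities (3.2) for $F=A_1'$ and $F=A_2'$, with weights $1$ and $\mu$:

$$\mu\int_{\Omega_2}|A_2''|^2\le\int_\Gamma(\xi_1\partial_s\eta_1-\mu\,\xi_2\partial_s\eta_2)+CN^2\lesssim NY+N^2 .$$

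The trace theorem gives $Y^2\lesssim\int_{\Omega_2}|A_2''|^2+N^2$. Hence $Y\lesssim N$, and so $\|f\|_{H^{5/2}}\lesssim N$. The term $\|f\|_{H^2}$ in $N$ is absorbed by interpolation with the case $k=-\frac12$. ∎

The zeros of $\Pi\circ W$ near the origin are $z_{1,2}=\pm i\sqrt{\epsilon/a_*}+O(\epsilon)$. They lie in $\Omega_2$. Let $\omega$ be a conformal embedding of $\mathcal M$ into the Riemann sphere, with its pole at a fixed point of $\Omega_2$. The closure of $\omega(\Omega_1)$ is a bounded closed Jordan domain. Therefore

$$\Psi=\frac\beta{2a_*}\log\big((\omega-\omega(z_1))(\omega-\omega(z_2))\big)$$

has a bounded holomorphic branch in $\Omega_1$.

The difference $\Psi-\Psi_0$ extends holomorphically to a fixed disc about $0$, with uniformly bounded derivatives. Away from $0$, the derivatives of $\Psi$ on $\Gamma^\epsilon$ are uniformly bounded. Put $\tilde\psi=\operatorname{Im}\Psi|_\Gamma$. By (5.2), $\tilde\psi_s$ satisfies the bounds in (5.1).

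The Cauchy–Riemann equations give $\Lambda_1\tilde\psi=\partial_s\operatorname{Re}\Psi$. Hence

$$\Lambda(\psi-\tilde\psi)=(\kappa+G-\operatorname{Re}\Psi)_s-\mu\Lambda_2\tilde\psi .$$

By (5.2) and Lemma 3(d), the right side is $O_2(1)$ and has $H^1$ norm $\lesssim L^{-3}\ell^{-1/2}$. Lemma 6 gives (5.1).

### Proof of (5.1) when $\mu=0$

Here $h^\pm=\pm h$ and $\gamma_*=0$. By the maximum principle, $p_1$ is uniformly bounded. Schauder estimates then bound $v$ and $v_s$ away from the origin.

In the part $|x|\le r$ of the neck, $\tilde p=p_1+G+\operatorname{Re}\Psi_0$ is harmonic and uniformly bounded. It has the same boundary value $g(x)=\operatorname{Re}\Psi_0-\kappa$ on both graphs. By (5.2), $|g|+|g'|+|g''|+d|g'''|\lesssim1$.

Fix $|x_0|\le r/2$ and put $d_0=d(x_0)$. Let $h_0\simeq d_0^2$ be the maximum of $h$ on $|x-x_0|\le d_0/2$. On this part of the neck,

$$|\tilde p-g(x_0)-g'(x_0)(x-x_0)|\le Ch_0^2\cosh\frac{x-x_0}{h_0}\,\cos\frac y{h_0}.$$

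To see this, note that the right side is harmonic. It dominates $(x-x_0)^2$ on the graphs, and it dominates a large constant at the two ends, because $h_0^2(d_0/h_0)^4\simeq1$. The maximum principle gives the inequality.

The left side is therefore $O(h_0^2)$ for $|x-x_0|\le h_0$. Boundary Schauder estimates at scale $h_0$ give $|\nabla\tilde p|+|\nabla^2\tilde p|\lesssim1$ on the section $x=x_0$. Since

$$v=\partial_n(G-\tilde p)-\partial_s\operatorname{Im}\Psi_0 ,$$

the bounds (5.1) follow from (5.2).

### End of the proof

It remains to check the condition on $Z$. By (5.1), Lemma 4 applies. On $|x|\le\ell$ we have $h=\Pi\,(1+O(1/L))$ and $h_{xxx}=\beta x/\Pi+O(1)$. So (3.4) gives

$$\|q-\beta x\|_{\mathrm L^2(-\ell,\ell)}\lesssim L^{-3}\ell^{3/2}.$$

By (5.1), the function $q-q(0)-cx$ obeys the same bound. Hence so does the affine function $q(0)+(c-\beta)x$. It follows that $|q(0)|/\ell+|c-\beta|\lesssim L^{-3}$.

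Thus $\Gamma^\epsilon$ satisfies (H) with $M$ independent of $\epsilon$. For fixed $\epsilon$, the velocity $v\in H^1$ and the numbers $m,X,a,Z$ depend continuously on the curve in $C^5$. So a whole $C^5$-neighbourhood of $\Gamma^\epsilon$ satisfies (H) with $2M$ in place of $M$. Since $\Gamma^\epsilon\to\Gamma_*$ in $C^2$, Proposition 5 proves Theorem 1. ∎

## 6. Proof of Theorem 2

Place the zero of $h_*$ at the origin and put $a_*=h_*''(0)/2$. For a positive solution of (1.2), set

$$q=hh_{xxx},\quad v=-q_x,\quad\kappa=h_{xx},\quad s=x,\quad\nu=1,\quad E=\|q_{xx}\|^2,\quad D=\int\frac{q_t^2}h ,$$

with norms taken over one period. We run the proof of Proposition 5 with these definitions. The relations (2.2) and (3.4) hold exactly, and

$$\|q/d\|^2\simeq\int qh_{xxx}=\int vh_{xx}\lesssim1 .$$

Only the two energy computations change.

For Step 1, pair the identity $(q/h)_t=-q_{xxxx}$ with $q_t$. This gives $\frac12\dot E+D=-\int qq_xq_t/h^2$. By (4.2),

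$$\dot E+D\le\int\frac{q^2q_x^2}{h^3}\lesssim L^{-8}\ell^{-3},$$

which is (4.7).

Step 3 is replaced by

$$\frac d{dt}\|v\|^2=-2\int q_{xx}q_t\lesssim E^{1/2}D^{1/2}\lesssim S .$$

Steps 2 and 4–7 apply to the graph of $h$. In Step 4, the bound $\|q_t/d\|\lesssim D^{1/2}$ now holds by definition. In Step 7, we use that a solution bounded in $H^3$ and bounded away from zero can be continued, by standard parabolic theory.

As initial datum take $h=h_*+\zeta\phi$. Near the origin,

$$q=\big(\Pi+O^*(d^2/L+d^3)\big)\big(\beta x/\Pi+O^*(1)\big)=\beta x+O^*(L^{-3}d+d^2),$$

and $q$ is uniformly smooth elsewhere. So (H) holds, and it persists under small $C^5$ perturbations after doubling $M$. The rupture law is (4.18) with $\nu_T=1$ and $2a_T=h_{xx}(X_T,T)$. ∎
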